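# On the singular set in the nonlinear obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the obstacle problem for smooth nonlinear elliptic operators, including the minimal surface operator and convex fully nonlinear operators. We prove that, outside a set of dimension at most $n-2$, the singular set is covered by countably many $C^\infty$ hypersurfaces. We also prove that Schaeffer's conjecture on generic regularity holds for these operators in dimensions $n\le4$. In higher dimensions the singular set generically has dimension strictly less than $n-4$. The monotonicity formulas of the linear theory are replaced by a dichotomy between decay and doubling.

## 1. Introduction

This paper concerns the free boundary $\partial\{u>0\}$ of the solutions of
$$u\in C^{1,1}_{\rm loc}(\Omega),\qquad u\ge0,\qquad F[u]:=F(D^2u,\nabla u,x)=0\ \text{ in }\{u>0\},\tag{1.1}$$
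where $\Omega\subset\mathbb R^n$ is open, $n\ge2$, and

- $F(M,\xi,x)$ is smooth, and convex in $M$;
- for $(\xi,x)$ in compact sets, $F$ is uniformly elliptic and $|\partial_\xi F|+|\partial_xF|\le C(1+|M|)$;
- $F(0,0,x)<0$.

The two main examples are:

**(a)** the fully nonlinear problem $G(D^2u)=\chi_{\{u>0\}}$, with $G$ smooth, convex, uniformly elliptic and $G(0)=0$;

**(b)** $u=v-\varphi$, where $v$ is a Lipschitz minimizer of $\int f(\nabla v)$ under the constraint $v\ge\varphi$. Here $f,\varphi$ are smooth, $D^2f>0$ and $\operatorname{div}\nabla f(\nabla\varphi)<0$. The choice $f(\xi)=\sqrt{1+|\xi|^2}$ gives minimal graphs over an obstacle.

A point $x_0$ belongs to the *singular set* $\Sigma(u)$ if
$$u(x_0+x)=p(x)+o(|x|^2)$$
for a homogeneous quadratic polynomial $p\not\equiv0$. Then $p\ge0$ and $F(D^2p,0,x_0)=0$. The *top stratum* consists of the points where $\{p=0\}$ is a hyperplane. In both examples the solutions are $C^{1,1}_{\rm loc}$, and the free boundary is a smooth hypersurface near each of its points outside $\Sigma(u)$. See [L, SY1] for (a), [C1, FGS] for (b), and [KN] for higher regularity.

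### 1.1. Previous results

For the Laplacian, Caffarelli [C2] covered the singular set by $C^1$ manifolds, and a logarithmic modulus was found in [CSV]. Figalli and Serra [FSe] discovered that Almgren's frequency is monotone for $u-p$. Building on this, Franceschini and Zatoń [FZ] showed that the singular set lies locally in a $C^\infty$ hypersurface, up to a set of dimension $n-2$.

Schaeffer [S] conjectured that free boundaries are generically smooth. For the Laplacian this was proved by Monneau [M] for $n=2$ and by Figalli, Ros-Oton and Serra [FRS] for $n\le4$. The latter show that $\mathcal H^{n-4}(\Sigma)=0$ for almost every member of an increasing family of solutions.

These higher order results rest on monotonicity formulas, and much less is known for nonlinear operators. For (b), the $C^1$ stratification is due to Focardi, Geraci and Spadaro [FGS]; see also [BGF] for anisotropic area functionals. For (a), Savin and Yu [SY1] obtained $C^{1,\alpha}$ regularity of the top stratum and a logarithmic modulus for the other strata. In [SY2] they reached $C^{1,\beta}$ for every $\beta<1$, outside lower dimensional subsets. To our knowledge, neither higher order regularity of the singular set nor generic regularity in dimension $n\ge3$ was known for (a) or (b).

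### 1.2. Main results

**Theorem 1.1.** *Let $u$ solve (1.1). There is a set $\Sigma^\infty\subset\Sigma(u)$ such that*

1. *$\dim_{\mathcal H}(\Sigma(u)\setminus\Sigma^\infty)\le n-2$;*
2. *$\Sigma^\infty$ is covered by countably many $C^\infty$ hypersurfaces, and $u$ has a Taylor expansion of every order at each point of $\Sigma^\infty$.*

Let $(u^t)_{t\in I}$, with $I$ an open interval, be a family of solutions that is nondecreasing in $t$ and bounded in $C^{1,1}$ on compact subsets of $\Omega\times I$. We call it *strictly increasing* if
$$\liminf_{s\downarrow t}\frac{u^s(z)-u^t(z)}{s-t}>0\qquad\text{whenever }u^t(z)>0.\tag{1.2}$$

**Theorem 1.2.** *There is $\alpha=\alpha(n)>0$ such that, for every strictly increasing family and almost every $t$,*
$$\Sigma(u^t)=\emptyset\ \text{ if }n\le4,\qquad \dim_{\mathcal H}\Sigma(u^t)\le n-4-\alpha\ \text{ if }n\ge5.$$
*In particular, in examples (a) and (b) with $n\le4$, the free boundary is smooth for almost every $t$.*

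The gain $\alpha$ improves the bound of [FRS] even for the Laplacian. We do not prove generic smoothness for $n\ge5$, and unlike [FZ] we do not obtain a single hypersurface in Theorem 1.1.

**Remark 1.3.** Condition (1.2) holds when one raises the boundary data. Let $u^t$ solve (1.1) near the closure of a smooth bounded domain $D$, or up to its boundary, with locally uniform $C^{1,1}(\overline D)$ bounds and $u^t=g+t>0$ on $\partial D$. By comparison, $(u^s-u^t)/(s-t)$ is nonnegative. It solves a linear uniformly elliptic equation in $\{u^t>0\}$ and equals $1$ on $\partial D$. Every component of $\{u^t>0\}$ reaches $\partial D$, because $F(0,0,x)<0$ excludes positive interior maxima. A boundary barrier and a Harnack chain give (1.2).

The key idea comes from the work of Abbatiello, Andreucci and Spadaro [AAS] on the nonlinear thin obstacle problem, which adapts an argument of Simon and Wickramasekera [SW]. One fixes an exponent $\gamma$ that is not a homogeneity of the linearized problem. Then either the solution decays like $r^\gamma$, or it satisfies a doubling condition at all small scales. In the second case the nonlinearity is a negligible perturbation and the frequency is almost monotone. We apply this alternative to the distance of $u$ from three families of approximate solutions.

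Other ideas are borrowed as well. Polynomial approximate solutions, and the comparison of the dimension of a set of singular points with the rate at which it disappears, come from [FRS, FZ]. Linearization by the maximum principle is in the spirit of [SY1], and the counting of scales is that of Cheeger and Naber [CN]. A power gain at cubic points was first obtained for the thin obstacle problem in [FT], using [SY3].

## 2. Frequency function

### 2.1. Preliminaries

Fix a singular point. After an affine change of variables it is the origin and $\partial_MF(D^2p,0,0)=\mathrm{Id}$. On the top stratum we also arrange $p=\frac\kappa2x_n^2$. The linear parts of these changes of variables stay in a compact set when the point does. We write $x=(x',x_n)$, $H=\{x_n=0\}$, and
$$v_r(x)=\frac{v(rx)}{r^2},\qquad F_r[v]=F(D^2v,r\nabla v,rx),\qquad \|v\|_\rho^2=\frac1{|B_\rho|}\int_{B_\rho}v^2 .$$
The radii $r$ are always powers of $2$.

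Since $D^2u=0$ a.e. on $\{u=0\}$, we have $F_r[u_r]\le0$ a.e., and hence in the viscosity sense. For functions bounded in $C^{1,1}$,
$$F_r[v]-F_r[\tilde v]=\mathcal L(v-\tilde v),\tag{2.1}$$
where $\mathcal L=a:D^2+b\cdot\nabla$ is uniformly elliptic with measurable coefficients and $|b|\le Cr$. We use the local maximum principle and the weak Harnack, Harnack and Hölder estimates for such operators [GT, Chapter 9]. Where rescaled solutions are positive and converge uniformly, they converge in $C^2_{\rm loc}$ [CC, Theorem 8.1].

A *thin obstacle solution* is a continuous superharmonic function $w$ on $\mathbb R^n$ that is nonnegative on $H$ and harmonic outside $H\cap\{w=0\}$. Its odd part in $x_n$ is harmonic, and its even part is again a solution. Let $\Lambda$ be the set of degrees of nonzero homogeneous solutions. We need the following facts.

**(A1)** The logarithm of the mean of $w^2$ on $\partial B_\rho$ is convex in $\log\rho$. It is affine on an interval only if $w$ is homogeneous [ACS]. By Hölder's inequality the same holds for $\log\|w\|_\rho$.

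**(A2)** $\Lambda$ does not meet the intervals $(2m,2m+1)$, $m\ge0$ [FSa], nor $(\frac32,2)$ [ACS]. There is $\alpha=\alpha(n)\in(0,\frac12]$ with $\Lambda\cap(3,3+\alpha)=\emptyset$ [SY3].

**(A3)** Even homogeneous solutions of degree $2$ are harmonic polynomials [GP]. Those of degree $3$ vanish on $H$ [FRS], so they have the form $-\kappa|x_n|\,(x'\cdot Ax'-\frac13(\operatorname{tr}A)x_n^2)$ with $A\ge0$.

### 2.2. Approximate solutions

**Lemma 2.1.** *Let the origin be in the top stratum, let $k\ge2$ be even and let $K=2k^2$. For every $r\ge0$ and every polynomial $g(x')$ of degree at most $k-1$ with $g(0)=0$, there is a unique polynomial $a$ of degree at most $K$, with $a(0)>0$, such that*
$$\phi_g^r=a\,(x_n-g),\qquad S^r_g=\tfrac12(\phi^r_g)^2\qquad\text{satisfy}\qquad F_r[S_g^r]=O(|x|^{K+1}).$$
*The* sheet *$S_g^r$ depends smoothly on $(g,r)$. Moreover $S^0_0=p$ and $(S^r_g)_\rho=S^{\rho r}_{g(\rho\,\cdot)/\rho}$. The derivative in $g$ at $(0,0)$ maps $\dot g$ to the odd harmonic polynomial whose derivative $\partial_n$ on $H$ is $-\kappa\dot g$.*

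**Proof.** Let $\nu=e_n-\nabla g(0)$ and let $a_i$ be the homogeneous parts of $a$. The equation $F(a_0^2\,\nu\otimes\nu,0,0)=0$ determines $a_0>0$. The term of degree $i\ge1$ in $F_r[S^r_g]$ is $L(a_0a_i(\nu\cdot x)^2)$ plus terms that depend only on $r,g,a_0,\dots,a_{i-1}$. Here $L$ is elliptic with constant coefficients. The map $b\mapsto L((\nu\cdot x)^2b)$ is injective on homogeneous polynomials of degree $i$, by uniqueness for the Cauchy problem. So it is bijective, and $a_i$ is determined.

Uniqueness gives the scaling identity. The derivative in $g$ has degree at most $K+2$ and its Laplacian is $O(|x|^{K+1})$, so it is harmonic. Its Cauchy data on $H$ are read from the formula for $S^r_g$. ∎

We use three classes of *models* $P^r_\pi$. Each has a parameter space $X=\bigoplus X_i$, a constraint set $\mathcal K\subset X$ and an exponent $\gamma$.

- **Class $Q$**, with $\gamma=\frac52$. Here $X=X_2$ is the space of traceless symmetric matrices and $\mathcal K=\{D^2p+\pi\ge0\}$. For small $\pi$ we set $P^r_\pi=\frac12x\cdot Bx$, where $B=c\,(D^2p+\pi)$ and $c\approx1$ solves $F(B,0,0)=0$.
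- **Class $T_k$**, with $\gamma=k+\frac12$. Here $\pi=g$, $\mathcal K=X$ and $P^r_\pi=S^r_g$. For $2\le i\le k$, the space $X_i$ consists of the homogeneous $g$ of degree $i-1$.
- **Class $C_k$** ($k\ge4$), with $\gamma=\frac72$. Here $\pi=(g,A)$, where $A$ is a symmetric matrix of order $n-1$, counted in $X_3$, and $\mathcal K=\{A\ge0\}$. With $g^\pm=g\pm x'\cdot Ax'$ we set
$$P^r_\pi=\tfrac12\max(\phi^r_{g^+},0)^2+\tfrac12\min(\phi^r_{g^-},0)^2 .$$

We call $B$, respectively $A$, the *matrix* of the model. The *defect* of a model in a ball is the supremum there of $|F_r[P^r_\pi]|$. In class $C_k$ it is instead the larger of the defects of the two sheets $S^r_{g^\pm}$.

Let $\pi\mapsto\pi_\rho$ multiply $X_i$ by $\rho^{i-2}$. This map preserves $\mathcal K$, and $(P^r_\pi)_\rho=P^{\rho r}_{\pi_\rho}$. Locally uniformly, as $\pi,\pi',r\to0$,
$$P^r_0=p+O(r),\qquad P^r_{\pi'}-P^r_\pi=J(\pi'-\pi)+o(|\pi'-\pi|).\tag{2.2}$$
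The linear map $J$ is injective, and $JX_i$ consists of $i$-homogeneous functions. Its range is as follows:

- in class $Q$, the homogeneous harmonic quadratics;
- in class $T_k$, the span of the odd harmonic polynomials of degrees $2,\dots,k$;
- in class $C_k$, the latter span together with the cubics in (A3), with $A$ of any sign.

### 2.3. Excess and frequency

Choose $\delta_0,r_0>0$ so that $\|P^r_{\pi'}-P^r_\pi\|_1$ is comparable to $|\pi'-\pi|$ when $|\pi|,|\pi'|\le\delta_0$ and $r\le r_0$. Define the *excess* and the *frequency* by
$$e(r)=\min_{\pi\in\mathcal K,\ |\pi|\le\delta_0}\|u_r-P^r_\pi\|_1,\qquad E(r)=r^2e(r),\qquad N(r)=\log_2\frac{E(2r)}{E(r)},$$
and let $\pi(r)$ be a minimizer. By scaling and (2.2),
$$E(r/2)\le CE(r),\qquad |\pi(r)|\le C(\|u_r-p\|_1+r),\qquad|\pi(r/2)-\pi(r)_{1/2}|\le Ce(r).\tag{2.3}$$

Class $T_2$ is used at every point of the top stratum. Classes $T_k$ and $C_k$ with $k\ge4$ are used only where
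$$\|u-p\|_r\le C_0r^{5/2}\qquad\text{for }r\le 1/C_0.\tag{2.4}$$
Class $Q$ is used only under condition (Z) below, and class $C_k$ only under condition (Y). Each asks that every sequence of radii tending to zero have a subsequence $r_j$ and a subspace $V\subset\{p=0\}$ with $\dim V\le n-2$ such that, on every compact set disjoint from $V$ and for large $j$:

**(Z)** $u_{r_j}>0$;

**(Y)** $u_{r_j}=0$ on the graph of $g_j$, where $\pi(r_j)=(g_j,A_j)$.

In all these situations, on every fixed ball,
$$|\pi|\le C(\|u_r-p\|_1+r)\quad\Longrightarrow\quad\text{the defect of }P^r_\pi\text{ is }o(r^{\gamma-2}).\tag{2.5}$$
Indeed, in class $Q$ the defect is $O(r)$. For a sheet put $\tau=r^{1/(2k)}$. Either $g$ is linear or $|g|\le Cr^{1/2}$, so $\tau g(\cdot/\tau)$ is bounded. By the scaling identity the defect is $O(\tau^{K+1})=O(r^k)$.

We call $r$ a *doubling radius* if
$$E(r)\ge r^\gamma\qquad\text{and}\qquad E(\rho r)\le\rho^\gamma E(r)\quad\text{for }1\le\rho\le r_0/r .$$

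## 3. Blowup sequences

### 3.1. Compactness under doubling

**Proposition 3.1.** *Let $r_j\to0$ be doubling radii. Put $P_j=P^{r_j}_{\pi(r_j)}$, $e_j=e(r_j)$ and $w_j=(u_{r_j}-P_j)/e_j$. A subsequence of $w_j$ converges in $L^2_{\rm loc}(\mathbb R^n)$ to a* blowup *$w$, and*
$$E(\rho r_j)/E(r_j)\to\|w\|_\rho\qquad\text{for every }\rho\in2^{\mathbb Z}.\tag{3.1}$$
*In class $Q$, $w$ is harmonic. In class $C_k$, it is harmonic off $H$ and vanishes continuously on $H$. In class $T_k$, the convergence is locally uniform and $w$ is a thin obstacle solution whose odd part has no components of degree $2,\dots,k$.*

**Proof.** *Step 1: bounds.* Fix $\rho$ and let $\pi_j^\rho=\pi(\rho r_j)_{1/\rho}$. By doubling and (2.3), the corresponding model is within $C_\rho e_j$ of $u_{r_j}$ in $L^2(B_\rho)$. Comparing it with $P_j$ on $B_{\min(1,\rho)}$ gives $|\pi_j^\rho-\pi(r_j)|\le C_\rho e_j$. Hence $w_j$ is bounded in $L^2_{\rm loc}$.

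By (2.5) the defects are $o(e_j)$. Where $w_j>0$ we have $u_{r_j}>0$, and where $w_j<0$ we have $P_j>0$. So (2.1) gives
$$\mathcal L_jw_j\ge-o(1)\ \text{ on }\{w_j>0\},\qquad\mathcal L_jw_j\le o(1)\ \text{ on }\{w_j<0\}.\tag{3.2}$$
Thus $w_j^\pm$ are subsolutions up to $o(1)$, and $w_j$ is locally bounded.

On an open set where eventually $u_{r_j}>0$ and $P_j$ is a single polynomial, $\mathcal L_jw_j=o(1)$ and $\mathcal L_j\to\Delta$. A subsequence of $w_j$ converges there locally uniformly to a harmonic function. This applies outside $V$ in class $Q$, and outside $H$ otherwise. By boundedness the convergence holds in $L^2_{\rm loc}(\mathbb R^n)$.

*Step 2: classes $Q$ and $C_k$.* In class $Q$, the set $V$ is removable for bounded harmonic functions. In class $C_k$, condition (Y) shows that $w_j$ vanishes on the graph of $g_j$ away from $V$. These graphs converge smoothly to $H$. By (3.2) and a barrier, $|w|\le C|x_n|$ near each point of $H\setminus V$. Reflect oddly from either side and remove $V$.

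*Step 3: class $T_k$.* Write $P_j=\frac12\phi_j^2$. Now $\mathcal L_jw_j\le o(1)$ everywhere, and $w_j\ge0$ on $\{\phi_j=0\}$. A barrier on each side gives $w_j\ge-C|\phi_j|$ on compact sets.

At a point $z$ of $Z_j=\{u_{r_j}=0\}$ we have $w_j(z)=-\phi_j(z)^2/(2e_j)\le0$. Hence $|\phi_j(z)|\le Ce_j$. For $e_j\le\rho\le1$, the function $w_j+C\rho$ is therefore nonnegative in $B_{4\rho}(z)$ and at most $C\rho$ at $z$. The weak Harnack inequality, followed by the local maximum principle for $w_j^+$, gives $w_j\le C\rho$ in $B_\rho(z)$. Thus, on compact sets,
$$|w_j|\le C(\operatorname{dist}(\cdot,Z_j)+e_j).$$
Together with the Hölder estimate outside $Z_j$, this gives locally uniform convergence of a subsequence. The limit is nonnegative on $H$. It vanishes on the limit set of $Z_j$, which lies in $H$, and is harmonic elsewhere.

Suppose a smooth $\psi$ touches $w$ strictly from below. Then $u_{r_j}-P_j-e_j\psi$ has local minima at nearby points, and there $F_{r_j}[P_j+e_j\psi]\le0$. Dividing by $e_j$ gives $\Delta\psi\le0$ at the touching point. So $w$ is superharmonic.

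*Step 4: proof of (3.1).* Pass to a Kuratowski limit $\mathcal K_\infty$ of the sets $(\mathcal K-\pi(r_j))/e_j$. By (2.2) and Step 1,
$$E(\rho r_j)/E(r_j)\to\min_{\sigma\in\mathcal K_\infty}\|w-J\sigma\|_\rho .$$
Expanding in spherical harmonics, we write $w=w^\perp+\sum w^{(i)}$, where $w^{(i)}\in JX_i$ and $w^\perp$ is orthogonal to $JX$ on every ball centred at $0$. Then
$$\|w-J\sigma\|^2_\rho=\|w^\perp\|_\rho^2+\sum_i\rho^{2i}\|w^{(i)}-J\sigma_i\|_1^2 .$$
Since $\mathcal K_\infty$ is a product of subsets of the $X_i$, the minimizers do not depend on $\rho$. For $\rho=1$ the minimum is $1=\|w\|_1$, so $\sigma=0$ is a minimizer. This proves (3.1). In class $T_k$, where $\mathcal K_\infty=X$, it also gives $w^{(i)}=0$. ∎

In every class, $\log\|w\|_\rho$ is convex in $\log\rho$, and it is affine on an interval only if $w$ is homogeneous. The degree is then an integer in classes $Q$ and $C_k$, and an element of $\Lambda$ in class $T_k$. By (A2), it is never $\gamma$.

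### 3.2. Dichotomy and quasi-monotonicity

**Proposition 3.2.** *Exactly one of the following alternatives holds.*

- *The point is* fast*: $E(r)\le Cr^\gamma$ for all $r\le r_0$.*
- *The point is* slow*: all small radii are doubling, and $E(r)/r^\gamma\to\infty$.*

*At a slow point $N$ is bounded, $N\le\gamma$ for small $r$, and*
$$N(r/2)\le N(r)+o(1).\tag{3.3}$$
*If $N(r_j/2)-N(r_j)\to0$, every blowup along $r_j$ is homogeneous, and its degree is a limit point of $N(r_j)$.*

**Proof.** We claim that there are $c,r_1>0$ such that every doubling radius $r\le r_1$ satisfies
$$E(r/2)\ge(1+c)2^{-\gamma}E(r).$$
Otherwise we obtain a blowup with $\|w\|_1=1$, $\|w\|_{1/2}\le2^{-\gamma}$ and $\|w\|_2\le2^\gamma$. By convexity, $\log\|w\|_\rho$ is then affine with slope $\gamma$ for $\frac12\le\rho\le2$. This is impossible.

In particular $r/2$ is again doubling. So a single doubling radius $r\le r_1$ forces the slow alternative. If there is none, then
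$$E(r)/r^\gamma\le\max\Big\{1,\max_{s>r_1}E(s)/s^\gamma\Big\},$$
because the largest radius violating this bound would be doubling. The remaining statements follow from (2.3), (3.1) and convexity. ∎

**Remark 3.3.** In class $T_k$, the radius $r_1$ is uniform over the points of a compact set that satisfy (2.4) with the same $C_0$. Indeed, (2.2)–(2.5) are uniform there. So the proof of Proposition 3.1 applies unchanged to a sequence of centres, after passing to a subsequence along which the normalized operators converge. Hence the constant in the fast alternative is uniform too.

At a slow point let $\underline\lambda$ and $\overline\lambda$ be the lower and upper limits of $N(r)$ as $r\to0$. For every $\varepsilon>0$ and small $r$,
$$r^{\overline\lambda+\varepsilon}\le E(r)\le r^{\underline\lambda-\varepsilon}.\tag{3.4}$$
If $\underline\lambda=\overline\lambda$, all blowups are homogeneous of this degree. Otherwise $N$ crosses each value in $(\underline\lambda,\overline\lambda)$ upwards infinitely often. By (3.3), each such value is the degree of a homogeneous blowup. Finally, since $N$ is bounded, (3.3) gives
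$$\sum_{i\le\ell}|N(2^{-i-1})-N(2^{-i})|=o(\ell),\tag{3.5}$$
where the sum starts at a fixed large index.

**Lemma 3.4.** *Suppose $E(r)\le Cr^\beta$, with $2<\beta\le\gamma$ and $\beta\notin\mathbb N$. There is $\hat\pi\in\mathcal K$, with no component in $X_2$, such that*
$$\|u_r-P^r_{\hat\pi_r}\|_1\le C'r^{\beta-2}\qquad\text{for small }r.$$
*The models $P^r_{\hat\pi_r}$ are the rescalings of a single function $\hat P=p+O(|x|^3)$, and their defects are $o(r^{\beta-2})$. The constants depend only on $C$, $\beta$, the class and local bounds for $F$.*

**Proof.** Let $b_i(r)$ be the component of $\pi(r)_{1/r}$ in $X_i$. By (2.3), $|b_i(r/2)-b_i(r)|\le Cr^{\beta-i}$. If $i<\beta$, let $\hat\pi_i$ be the limit of $b_i(r)$, which is zero for $i=2$. If $i>\beta$, let $\hat\pi_i=0$. In both cases $|b_i(r)-\hat\pi_i|\le Cr^{\beta-i}$. Hence $|\pi(r)-\hat\pi_r|\le Cr^{\beta-2}$, and (2.2) gives the estimate. The defect is $O(r)$ in class $Q$ and $O(r^{K+1})$ otherwise. ∎

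### 3.3. Classification of singular points

Fix an even $k\ge4$. When two classes are in use, a subscript indicates the class.

A point of the top stratum that is fast for $T_2$ satisfies (2.4), by Lemma 3.4. If it is slow for $T_k$, then $\overline\lambda\ge\frac52$ by (3.4). By (A2), either $\underline\lambda\ge3+\alpha$ or $\underline\lambda=\overline\lambda=3$. So every singular point has one of the following types.

- **I.** It is in the top stratum, and fast for $T_2$ and $T_k$.
- **II.** It is in the top stratum, fast for $T_2$, and slow for $T_k$ with $\underline\lambda\ge3+\alpha$.
- **III.** It is in the top stratum, fast for $T_2$, and slow for $T_k$ with $\underline\lambda=\overline\lambda=3$.
- **IV.** It is not in the top stratum, or it is slow for $T_2$.

**Lemma 3.5.** *Condition (Y) holds at points of type III, and condition (Z) at points of type IV.*

**Proof.** *Type III.* Along a subsequence, the blowup in class $T_k$ is an even cubic $q=J(0,A_*)$, with $A_*\ge0$ and $|A_*|\ge c$. Let $g_T$ be the optimal parameter in class $T_k$. Testing the class $C_k$ with $(g_T,e_TA_*)$ and using (2.2), we get
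$$e_C=o(e_T),\qquad\pi_C=(g_T,e_TA_*)+o(e_T).\tag{3.6}$$
Let $S_j=\frac12\phi_j^2$ be the sheet of the component $g_j$ of $\pi_C$. Then $(u_{r_j}-S_j)/e_T\to q$ locally uniformly.

Put $V=\ker A_*\subset H$, and let $z_j\in\{\phi_j=0\}$ converge to $z\in H\setminus V$. We have $q\le-c|x_n|$ near $z$. Fix $M>n/\kappa$ and set
$$\Psi_j=S_j+e_T\big(|x-z_j|^2-M\phi_j^2\big).$$
Choose $\delta$ so small that $q<\delta^2-M\kappa x_n^2$ on $\partial B_\delta(z)$. For large $j$ we then have $u_{r_j}<\Psi_j$ on this sphere, while $\Psi_j\ge0$ and $F_{r_j}[\Psi_j]<0$ in the ball. At a positive maximum of $u_{r_j}-\Psi_j$ we would have $0=F_{r_j}[u_{r_j}]\le F_{r_j}[\Psi_j]$. So $u_{r_j}\le\Psi_j$, and $u_{r_j}(z_j)=0$. This proves (Y).

*Type IV.* Outside the top stratum take $V=\{p=0\}$. At a slow point for $T_2$ we have $E=o(r^2)$, so $2\le\overline\lambda\le\frac52$. By (A2), $\underline\lambda=\overline\lambda=2$. By (A3), each blowup $q$ is an even harmonic quadratic, nonnegative and not identically zero on $H$. By uniform convergence, the zeros of $u_{r_j}$ accumulate only on $V=H\cap\{q=0\}$. ∎

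We split type III into III$_f$ and III$_s$ according to whether the point is fast or slow for $C_k$. We split type IV in the same way, using the class $Q$. A point of type IV$_f$ is not in the top stratum: by Lemma 3.4 it satisfies (2.4), so it cannot be slow for $T_2$.

**Lemma 3.6.** *At a point of type III$_s$ or IV$_s$, let $e$ be the excess in class $C_k$ or $Q$ respectively. There are $c>0$ and parameters $\pi'(r)=\pi(r)+O(e(r))$, not required to lie in $\mathcal K$, such that*
$$\|u_r-P^r_{\pi'(r)}\|_R=o(e(r))\qquad\text{for every }R.$$
*For small $r$, the matrix of this model has at least two eigenvalues (type III$_s$), or three eigenvalues (type IV$_s$), of modulus at least $c\,e(r)$.*

**Proof.** In these classes the degrees are integers, so $\underline\lambda=\overline\lambda$ is an integer smaller than $\gamma$. In class $Q$ it is $2$, because $E=o(r^2)$. In class $C_k$ it is $3$, because $E_C\le E_T\le r^{3-\varepsilon}$.

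In both cases all blowups belong to $JX$. Let $J\sigma(r)$ be the $L^2(B_1)$ projection of $(u_r-P^r_{\pi(r)})/e(r)$ onto $JX$, and put $\pi'=\pi+e\sigma$. The approximation follows from (2.2).

By the definition of the excess, $\operatorname{dist}(\pi'(r),\mathcal K)\ge ce(r)$. So the matrix has an eigenvalue below $-ce(r)$. It remains to find the positive eigenvalues.

For type III$_s$, (3.6) gives one of size at least $ce_T\ge ce_C$. For type IV$_s$ outside the top stratum, $D^2p$ already has two.

On the top stratum, $e_T\ge r^{1/2}$ for the class $T_2$. The optimal sheet is $\frac12a_0^2(\nu\cdot x)^2+O(r)$, so $e_Q\le Ce_T$. Along subsequences the matrix is therefore
$$a_0^2\,\nu\otimes\nu+e_T(D^2q+o(1)),$$
with $\nu\to e_n$ and $q$ as in the proof of Lemma 3.5. Let $\zeta\perp\nu$ be a unit vector with $q(\zeta)\ge c$. On the plane spanned by $\nu$ and $\zeta$ the matrix is bounded below by $ce_T$. This gives two positive eigenvalues of the required size. ∎

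## 4. Proof of the smoothness of the singular set

Let $(u^t)$ be a nondecreasing family as in Section 1.2. We do not assume (1.2) here, so a single solution is included as a constant family. Put $\boldsymbol\Sigma=\{(x,t):x\in\Sigma(u^t)\}$ and $\operatorname{pr}(x,t)=x$. We freely split $\boldsymbol\Sigma$ into countably many relatively compact pieces on which finitely many constants attached to the points are uniform.

### 4.1. Comparing two singular points

A *colliding sequence* consists of points $(x_j,t_j),(y_j,s_j)\in\boldsymbol\Sigma$ in a compact subset of $\Omega\times I$ and radii $r_j\to0$ with $|x_j-y_j|\le r_j$. We require that $u_{r_j}-p\to0$ locally uniformly at both points.

Rescale both solutions by $r_j$ in the normalized coordinates of $(x_j,t_j)$. Call the rescalings $u_j$ and $\tilde u_j$, and let $z_j$ be the position of $y_j$. Along a subsequence, $z_j\to z$, $u_j\to p$, $\tilde u_j\to\tilde p(\cdot-z)$, and $\tilde u_j-u_j$ has a fixed sign.

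Then $D^2\tilde p-D^2p$ is semidefinite. Both matrices are zeros of the same elliptic function, so $\tilde p=p$. The affine function $p(\cdot-z)-p$ has a sign, and therefore
$$p(z)=0,\qquad\tilde u_j-u_j\to0\ \text{ locally uniformly}.\tag{4.1}$$
In the limit, the normalized coordinates at the two points differ by a translation and an isometry preserving $p$. On the top stratum we choose them with the same orientation of $x_n$.

Let $P_j,\tilde P_j$ be models of the same class at the two points. Their parameters tend to zero but need not lie in $\mathcal K$. Let $[\tilde P_j-P_j]$ be the norm of their difference in a fixed finite dimensional space of polynomials. In class $C_k$ we add the norms for the two sheets.

**Lemma 4.1.** *Let $[\tilde P_j-P_j]\le\delta_j\to0$, and let the defects be $o(\delta_j)$ on every ball. Along a subsequence, $(\tilde P_j-P_j)/\delta_j\to h$ in $L^2_{\rm loc}$, and $h$ is odd in class $T_k$. If $h$ does not change sign, then $[\tilde P_j-P_j]=o(\delta_j)$. In that case the matrix of $P_j$ satisfies $B_jz_j=o(\delta_j)$ in class $Q$, and $A_jz_j'=o(\delta_j)$ in class $C_k$.*

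**Proof.** Subtracting the equations shows that the limits of the normalized polynomial differences are harmonic.

In class $Q$, a harmonic $h$ of one sign is constant. Hence $\tilde B_j-B_j$ and $\tilde B_jz_j$ are $o(\delta_j)$. So $B_jz_j=o(\delta_j)$, and $h(0)=\lim z_j\cdot\tilde B_jz_j/(2\delta_j)=0$.

For two sheets, $\tilde S_j-S_j=\frac12(\tilde\phi_j+\phi_j)(\tilde\phi_j-\phi_j)$, and both $\phi_j$ and $\tilde\phi_j$ tend to $\sqrt\kappa\,x_n$. So $(\tilde\phi_j-\phi_j)/\delta_j$ is bounded, and the limit of $(\tilde S_j-S_j)/\delta_j$ is divisible by $x_n$. It is therefore odd. This settles class $T_k$.

In class $C_k$, $h$ is an odd harmonic polynomial on each side of $H$. If it has a sign, then $h=c_\pm|x_n|$ on $\{\pm x_n>0\}$, with $c_+c_-\ge0$. Write the zero sets of the sheets as graphs of functions $g_j^\pm$ and $\tilde g_j^\pm$ over $H$. Then
$$(\tilde g_j^\pm-g_j^\pm)/\delta_j\to\mp c_\pm/\kappa\qquad\text{in }C^1_{\rm loc}.$$
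The function $\tilde g_j^+-\tilde g_j^-$ vanishes at $z_j'$ together with its gradient, while $g_j^+-g_j^-=2x'\cdot A_jx'$. Comparing gradients at $z_j'$ gives $A_jz_j'=o(\delta_j)$. Comparing values then gives $c_++c_-=0$, so $c_\pm=0$. ∎

### 4.2. Dimension estimates

**Proposition 4.2.** *The projection of the set of points of type II, III or IV$_f$ has Hausdorff dimension at most $n-2$. For types III$_s$ and IV$_s$ the dimension is at most $n-3$, and there are no such points if $n=2$.*

**Proof.** The last assertion follows from the count of eigenvalues in Lemma 3.6. We treat three cases:

(i) type IV$_f$, with $m=n-2$;

(ii) types II and III, with $m=n-2$;

(iii) type III$_s$ or type IV$_s$, with $m=n-3$.

We work on a piece $\mathcal S$ where the constant $c$ of Lemma 3.6 is uniform. In case (i) we require instead a uniform lower bound on two eigenvalues of $D^2p$.

A point is *$\eta$-good at scale $r$* if $r\le\eta$ and $|u_r-p|\le\eta$ in $B_{1/\eta}$. In cases (ii) and (iii) we also require a number $e\in(0,\eta]$, a model $P$ and a function $q$ with
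$$\|u_r-P-eq\|_{L^2(B_{1/\eta})}\le\eta e .$$
The parameter of $P$ must have norm at most $\eta$, and its defect in $B_{1/\eta}$ must be at most $\eta e$.

- In case (ii), $P$ is in class $T_k$, and $q$ is an even homogeneous thin obstacle solution with $\|q\|_1=1$ and degree in $[3,k+\frac12]$.
- In case (iii), $q=0$ and the matrix of $P$ has the eigenvalues described in Lemma 3.6.

Fix a point and $\eta$. In cases (i) and (iii), all small scales are good. In case (ii), Proposition 3.2 and (3.5) show that the indices $i$ for which $2^{-i}$ is not good have density zero.

*Claim. For every $\theta\in(0,1)$ there is $\eta>0$ with the following property. If $\mathcal G\subset\mathcal S$ consists of points that are $\eta$-good at scale $r$, and $\operatorname{diam}\operatorname{pr}\mathcal G\le r$, then $\operatorname{pr}\mathcal G$ lies within distance $\theta r$ of an affine $m$-plane.*

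Suppose this fails for sets $\mathcal G_j$ with $\eta_j\to0$. Choose $(x_j,t_j)\in\mathcal G_j$. In cases (ii) and (iii), choose it so that its number $e_j$ is at least half the supremum over $\mathcal G_j$. Pass to a subsequence along which the data at this point converge, and define a subspace $V$ as follows.

- In case (i), $V=\{p=0\}$.
- In case (ii), $V=\{\zeta\in H:\partial_\zeta q=0\}$, where $q=\lim q_j$. We have $V\ne H$, since otherwise $q$ would be a multiple of $|x_n|$.
- In case (iii), $V$ is the limit of the spans of the eigenvectors other than the two or three distinguished ones. For type III$_s$ we view it as a subspace of $H$.

In each case $\dim V\le m$. Since the claim fails, there are $(y_j,s_j)\in\mathcal G_j$ forming a colliding sequence with $z\notin V$. In case (i) this contradicts (4.1).

In the other cases put $\delta_j=e_j+[\tilde P_j-P_j]$. Along a subsequence,
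$$(\tilde u_j-u_j)/\delta_j\to h+\tilde a\,\tilde q(\cdot-z)-a\,q,\qquad a=\lim e_j/\delta_j,\quad0\le\tilde a\le2a,$$
and the limit has a sign.

In case (iii), the limit is $h$. Lemma 4.1 gives $\delta_j/e_j\to1$, and shows that the matrix applied to $z_j$ (or $z_j'$) is $o(e_j)$. With (4.1) this gives $z\in V$, a contradiction.

In case (ii), $a>0$. Otherwise $h$ would have a sign while $[\tilde P_j-P_j]/\delta_j\to1$, against Lemma 4.1. Since $h$ is odd and $z\in H$, the even part
$$v=\tilde a\,\tilde q(\cdot-z)-a\,q$$
has a sign too. It is harmonic in $\{x_n>0\}$. By the Herglotz representation, $v(Rx)=O(R)$ as $R\to\infty$ for each $x$ with $x_n>0$. If $\lambda,\tilde\lambda\ge3$ are the degrees of $q,\tilde q$, this reads
$$\tilde aR^{\tilde\lambda}\tilde q(x-z/R)-aR^\lambda q(x)=O(R).$$
The leading order gives $\tilde\lambda=\lambda$ and $\tilde a\tilde q=aq$. The order $R^{\lambda-1}$ gives $\partial_zq=0$. Thus $z\in V$, and the claim is proved.

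Now let $\theta$ be a negative power of $2$, let $\eta$ be given by the claim, and let $\varepsilon>0$. Split $\mathcal S$ into countably many sets on each of which, for all $\ell\ge\ell_0$, every point has at most $\varepsilon\ell$ bad scales among $\theta,\dots,\theta^\ell$. There are at most $2^\ell$ patterns of good and bad scales.

Fix one pattern and refine a cover from diameter $\theta^i$ to diameter $\theta^{i+1}$. This multiplies the number of sets by at most $C\theta^{-m}$ at a good scale and by at most $C\theta^{-n}$ at a bad one, with $C=C(n)$. The projection is thus covered by $C'(2C)^\ell\theta^{-(m+n\varepsilon)\ell}$ sets of diameter $\theta^{\ell+1}$. Its dimension is at most
$$m+n\varepsilon+\frac{\log(2C)}{|\log\theta|}.$$
Let $\varepsilon\to0$ and $\theta\to0$. ∎

**Proof of Theorem 1.1.** Let $\Sigma^\infty$ be the set of points of type I for every even $k\ge4$. Proposition 4.2, applied to the constant family, gives the first assertion.

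Split $\Sigma^\infty$ into countably many relatively compact sets $\mathcal S$ on which (2.4) holds with a fixed $C_0$. By Remark 3.3 and Lemma 3.4, $\|u-\hat P\|_r\le C_kr^{k+1/2}$ uniformly on $\mathcal S$, for each even $k$. The local maximum principle, applied as in (3.2), turns this into a pointwise bound. So for $y\in\mathcal S$ there is a polynomial $T_{y,k}$ of degree at most $k$ with
$$|u(x)-T_{y,k}(x)|\le C_k|x-y|^{k+1/2}$$
in a neighbourhood of $y$ of uniform size.

These polynomials are consistent as $k$ varies. Comparing $T_{y,k}$ and $T_{y',k}$ on a ball of radius $2|y-y'|$ gives Whitney's compatibility conditions, which pass to $\overline{\mathcal S}$. Whitney's extension theorem provides $U\in C^\infty$ with these jets. On $\mathcal S$ we have $\nabla U=0$ and $D^2U=D^2p\ne0$. Near each of its points, $\mathcal S$ is therefore contained in a smooth hypersurface $\{\partial_\zeta U=0\}$. ∎

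## 5. Proof of generic regularity

Assume now (1.2). For $(x,t)\in\boldsymbol\Sigma$ we use the normalized coordinates and the norms centred at this point. Set $\mu=1$ for types I, II and III, and $\mu=0$ for type IV.

**Lemma 5.1.** *For every $(x,t)\in\boldsymbol\Sigma$ and $\varepsilon\in(0,1)$ there is $c>0$ such that*
$$\|u^s-u^t\|_r\ge c\min\{(s-t)r^{\mu+\varepsilon},\,r^2\}\qquad\text{for }0<s-t<c,\ \ r<c.$$

**Proof.** Fix a unit vector $\zeta$ with $p(\zeta)>0$, taking $\zeta=e_n$ if $\mu=1$. Put $d(r)=(u^s-u^t)(r\zeta)$. We claim that for a small dyadic $\theta$ there are $c_1,r_1>0$ such that
$$d(\theta r)\ge\min\{\theta^{\mu+\varepsilon}d(r),\,c_1r^2\}\tag{5.1}$$
for all $r\le r_1$ and all $s>t$ near $t$.

Otherwise there are $r_j\to0$ and $s_j$ such that $d_j=(u^{s_j}-u^t)_{r_j}\ge0$ satisfies
$$d_j(\theta\zeta)<\theta^{\mu+\varepsilon}d_j(\zeta),\qquad d_j(\theta\zeta)\to0 .$$
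Let $U=\{x_n>0\}$ if $\mu=1$. If $\mu=0$, let $U=\mathbb R^n\setminus V$, with $V$ given by (Z). The set $U$ is connected, and both solutions are eventually positive on its compact subsets.

By (2.1) and the Harnack inequality, $d_j\to0$ locally uniformly in $U$. So both rescaled solutions tend to $p$ in $C^2_{\rm loc}(U)$, and the operator for $d_j$ tends to $\Delta$. Along a subsequence, $d_j/d_j(\zeta)$ converges to a positive harmonic function $h$ in $U$ with $h(\zeta)=1$.

We have $h(\theta\zeta)\ge c_0\theta^\mu$, with $c_0$ independent of $\theta$ and $V$. For $\mu=1$ this is Hopf's estimate. For $\mu=0$, the function $h$ extends superharmonically across the polar set $V$. It is bounded below on a fixed ball around $\zeta$, so the mean value inequality applies. If $\theta^\varepsilon<c_0$ we have a contradiction, which proves (5.1).

Decrease $r_1$ so that $u^t(r_1\zeta)>0$. By (1.2), $d(r_1)\ge c(s-t)$ for $s$ near $t$. Since $\mu+\varepsilon<2$, iterating (5.1) gives the stated lower bound for $d(r)$ at the radii $\theta^ir_1$. The Harnack inequality near $r\zeta$ transfers it to the $L^2$ norms at all small radii. ∎

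**Lemma 5.2.** *Let $\mathcal S\subset\boldsymbol\Sigma$ be a relatively compact set on which Lemma 3.4 holds with the same class, exponent $\beta$ and constants. For $(x,t),(y,s)\in\mathcal S$ and small $r\ge|x-y|$,*
$$\|u^s-u^t\|_r\le Cr^\beta .$$

**Proof.** Otherwise there is a colliding sequence with $\|\tilde u_j-u_j\|_1/r_j^{\beta-2}\to\infty$. Let $P_j,\tilde P_j$ be the rescalings of the functions $\hat P$ at the two points, and let $\delta_j=[\tilde P_j-P_j]$. On every ball, $u_j-P_j$ and $\tilde u_j-\tilde P_j$ are $O(r_j^{\beta-2})$ in $L^2$, and the defects are no larger. Hence $\delta_j/r_j^{\beta-2}\to\infty$, and $(\tilde u_j-u_j)/\delta_j$ converges to the function $h$ of Lemma 4.1. So $h$ has a sign, and that lemma gives $\delta_j=o(\delta_j)$, which is absurd. ∎

**Proof of Theorem 1.2.** Take an even $k\ge n+2$ and a small $\varepsilon>0$. We claim that the points of each type split into countably many pieces $\mathcal S$ with
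$$\dim_{\mathcal H}\operatorname{pr}\mathcal S\le m,\qquad|s-t|\le C|x-y|^{\beta-\mu-2\varepsilon}\quad\text{for }(x,t),(y,s)\in\mathcal S,\tag{5.2}$$
where the parameters are as follows.

| type | class | $m$ | $\beta$ | $\mu$ | $m-(\beta-\mu)$ |
|---|---|---|---|---|---|
| I | $T_k$ | $n$ | $k+\frac12$ | $1$ | negative |
| II | $T_k$ | $n-2$ | $3+\alpha$ | $1$ | $n-4-\alpha$ |
| III$_f$ | $C_k$ | $n-2$ | $\frac72$ | $1$ | $n-\frac92$ |
| III$_s$ | $T_k$ | $n-3$ | $3$ | $1$ | $n-5$ |
| IV$_f$ | $Q$ | $n-2$ | $\frac52$ | $0$ | $n-\frac92$ |
| IV$_s$ | none | $n-3$ | $2$ | $0$ | $n-5$ |

The dimension bounds are those of Proposition 4.2. For the second inequality, split so that the constant $c$ of Lemma 5.1 is uniform and the pieces have small diameter. Let $t<s$.

In the first five rows, $E(r)\le Cr^{\beta-\varepsilon}$, by the fast alternative or by (3.4). After a further splitting, Lemmas 3.4 and 5.2 give
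$$\|u^s-u^t\|_r\le Cr^{\beta-\varepsilon}\qquad\text{for small }r\ge|x-y|,$$
and $\beta-\varepsilon>2$.

In the last row, (4.1) provides $\eta>0$ with the following property. If $|x-y|\le r\le\eta$ and $|u_r-p|\le\eta$ in $B_{1/\eta}$ at both points, then $\|u^s-u^t\|_r\le\frac c2r^2$. After a further splitting, the condition on $u_r-p$ holds for all small $r$, uniformly on each piece.

In every row, the minimum in Lemma 5.1 must therefore be attained by its first term. Taking $r$ comparable to $|x-y|$, or $r\to0$ if $x=y$, proves (5.2).

It remains to slice in $t$, as in [FRS]. Put $b=\beta-\mu-2\varepsilon$. Cover $\operatorname{pr}\mathcal S$ by sets of diameters $\rho_i$ with $\sum\rho_i^{m+\varepsilon}$ arbitrarily small. The values of $t$ over the $i$-th set lie in an interval $I_i$ of length at most $C\rho_i^b$.

If $m+\varepsilon\le b$, the set of values of $t$ that occur in $\mathcal S$ has measure zero. Otherwise,
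$$\int\sum_i\rho_i^{m+\varepsilon-b}\,\chi_{I_i}(t)\,dt\le C\sum_i\rho_i^{m+\varepsilon},$$
so $\mathcal H^{m+\varepsilon-b}(\{x:(x,t)\in\mathcal S\})=0$ for almost every $t$.

Since $\alpha\le\frac12$, the entries in the last column are all negative when $n\le4$, and all at most $n-4-\alpha$ when $n\ge5$. Letting $\varepsilon\to0$ along a sequence completes the proof. ∎
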